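\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\saw}{\operatorname{saw}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\oexp}{\overleftarrow{\exp}}
\newcommand{\sF}{\mathsf F}\newcommand{\sD}{\mathsf D}\newcommand{\sC}{\mathsf C}
\newcommand{\sX}{\mathsf X}\newcommand{\sZ}{\mathsf Z}\newcommand{\sK}{\mathsf K}
\newcommand{\sR}{\mathsf R}

\title{On the Anderson impurity model's free energy}
\author{Claude}
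\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove the Kondo effect for the symmetric Anderson impurity model with a wide conduction band, at every strength of the Coulomb repulsion. We show that the impurity keeps no residual entropy and that its magnetic susceptibility has a finite limit at zero temperature. We compute the ground-state energy, the spin and charge susceptibilities and the first thermal correction to the free energy. This confirms the Bethe Ansatz predictions of the early 1980s, including the exponentially small Kondo temperature and the limiting Wilson ratio $2$. The proof expresses the partition function through an eigenvalue of a transfer matrix, and rests on a uniform interlacement estimate for the corresponding nested Bethe roots.
\end{abstract}

\section{Introduction}

\subsection{Definition of the model}

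Anderson's model~\cite{And} describes one magnetic atom in a metal. It is the standard microscopic model for the Kondo effect~\cite{Kon}: however weakly the atom is coupled to the conduction electrons, its magnetic moment should be screened at low temperature. A general account is given in~\cite{Hew}.

Let $d_\sigma$ and $b_{l\sigma}$ be fermionic annihilation operators, with $\sigma\in\{\up,\dn\}$ and $l$ in a finite set, and put $m_\sigma:=d_\sigma^*d_\sigma-\frac12$. The symmetric Anderson Hamiltonian with repulsion $U$ and local fields $h=(h_\up,h_\dn)$ is
\[
H:=\sum_{l,\sigma}\big(\epsilon_l\,b_{l\sigma}^*b_{l\sigma}+V_l\,(b_{l\sigma}^*d_\sigma+d_\sigma^*b_{l\sigma})\big)+Um_\up m_\dn-\sum_\sigma h_\sigma m_\sigma ,\qquad \epsilon_l,V_l\in\R.
\]
At inverse temperature $\beta$, the band acts on the impurity only through the numbers
\[
\Sigma(\omega):=-\sum_l\frac{V_l^2}{i\omega+\epsilon_l},\qquad \omega\in\tfrac{2\pi}\beta(\Z+\tfrac12).
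\]
A \emph{wide-band limit} of width $\Delta>0$ is a sequence of finite bands along which $\Sigma$ is uniformly bounded and $\Sigma(\omega)\to i\Delta\sgn\omega$ for every $\omega$. The usual example is a flat band whose levels become dense and whose bandwidth then tends to infinity. Define the \emph{impurity partition function} by
\begin{equation}\label{eq:Z}
Z(\beta,h):=\Big(\frac{2\pi(\xi/e)^{2\xi}}{\Gamma(\frac12+\xi)^2}\Big)^2\ \lim\frac{\Tr e^{-\beta H}}{\Tr e^{-\beta H}|_{U=h=0}},\qquad \xi:=\frac{\beta\Delta}{2\pi}.
\end{equation}
The limit exists and is entire in $(U,h)$; see Section~\ref{sec:Z}. The prefactor is the contribution of the impurity to the partition function at $U=h=0$, after a divergent constant has been subtracted from the energy. The \emph{spin and charge susceptibilities} are
\[
\chi_s(\beta):=\tfrac1\beta\,\partial_t^2\log Z\big(\beta,(\tfrac t2,-\tfrac t2)\big)\big|_{t=0},\qquad
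\chi_c(\beta):=\tfrac1\beta\,\partial_t^2\log Z\big(\beta,(t,t)\big)\big|_{t=0}.
\]
An isolated atom with $U>0$ behaves as a free spin. The logarithm of its partition function is $\beta U/4+\log2+o(1)$, and it obeys Curie's law $\chi_s(\beta)\sim\beta/4$.

\subsection{Main results for the symmetric Anderson model}

From now on $U,\Delta>0$. It is convenient to introduce
\[
u:=\frac U{\pi\Delta},\qquad c:=U\Delta,\qquad \alpha:=\Delta-\tfrac i2U,\qquad \lambda_0:=\Delta^2-\tfrac14U^2,
\]
so that $\alpha^2=\lambda_0-ic$, as well as
\begin{align*}
X_s&:=\sqrt{\frac\pi{2u}}\,\exp\Big(\frac{\pi^2u}8-\frac1{2u}\Big)+\frac1{\sqrt{2\pi u}}\int_\R\frac{(1+x)\,e^{-x^2/2u}}{(1+x)^2+\pi^2u^2/4}\,dx,\\
X_c&:=\frac1{\sqrt{2\pi u}}\int_\R\frac{e^{-x^2/2u}}{1+(x+\pi u/2)^2}\,dx .
\end{align*}
Our first result concerns the free energy.

\begin{theorem}\label{thm:free}
For every $U,\Delta>0$, as $\beta\to\infty$,
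\[
\log Z(\beta,0)=-\beta E+\frac{\pi(X_s+X_c)}{6\Delta\beta}+o\big(\tfrac1\beta\big),
\]
where, with the explicit functions $\ell_c,\ell_s,\rho_c,\rho_s$ of Appendix~\ref{app:A},
\begin{equation}\label{eq:E}
E=\frac U4+\frac2\pi\re\Big(\alpha\log\frac\alpha\Delta\Big)+2\int_0^\infty\ell_c(k)\rho_c(-k)\,dk-\int_\R\ell_s(\lambda)\rho_s(\lambda)\,d\lambda .
\end{equation}
\end{theorem}

There is no constant term, so the entropy $\log2$ of the free spin has disappeared. The second result shows that Curie's law disappears as well.

\begin{theorem}\label{thm:chi}
For every $U,\Delta>0$,
\[
\lim_{\beta\to\infty}\chi_s(\beta)=\frac{X_s}{2\pi\Delta},\qquad \lim_{\beta\to\infty}\chi_c(\beta)=\frac{2X_c}{\pi\Delta}.
\]
\end{theorem}

In particular, as $u\to\infty$, the limiting spin susceptibility is equivalent to $1/(4T_K)$, where
\[
T_K=\sqrt{U\Delta/2}\;e^{-\pi U/(8\Delta)+\pi\Delta/(2U)}
\]
is the \emph{Kondo temperature}. The \emph{Wilson ratio} $2X_s/(X_s+X_c)$ compares $\chi_s$ with the thermal term of Theorem~\ref{thm:free}. It tends to $1$ as $u\to0$ and to $2$ as $u\to\infty$.

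Physicists have long known this picture. It emerged from the numerical renormalisation group of Wilson~\cite{Wil,KWW}, the Fermi-liquid theory of Nozi\`eres~\cite{Noz} and the perturbative work of Yamada~\cite{Yam}. The exact formulae were obtained by Wiegmann~\cite{Wie}, Kawakami and Okiji~\cite{KO} and Tsvelick and Wiegmann~\cite{TW}; see also~\cite{ZH}, and~\cite{Andrei} for the related $s$--$d$ model. These derivations diagonalise a Hamiltonian that is unbounded below. They assume that a certain Bethe state represents the ground state of the true model and that its roots condense, and at positive temperature they rely on the string hypothesis.

On the mathematical side, the Kondo effect was established for hierarchical approximations of the $s$--$d$ model by Benfatto, Gallavotti and Jauslin~\cite{BGJ,GJ}. For the Anderson model, we know of no earlier proof of the above formulae, nor even of the boundedness of $\chi_s(\beta)$ when $u$ is large. We stress that the wide-band limit is taken before $\beta\to\infty$, as in the physics literature just quoted. Finite bandwidths and the asymmetric model are not treated here.

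\subsection{Transfer matrix of the Anderson model and the Bethe Ansatz}

We exchange the roles of space and imaginary time. The band becomes a Fermi sea on a circle of length $\beta$, and the impurity becomes an operator acting on that sea. For the Kondo model this point of view goes back to~\cite{BLZ,FLS}.

Call $\varphi=(\varphi_\up,\varphi_\dn)\in(-\frac18,\frac18)^2$ an \emph{admissible twist} if
\[
\varphi_s:=\varphi_\dn-\varphi_\up>0\qquad\text{and}\qquad\varphi_c:=\varphi_\dn+\varphi_\up\ne0 .
\]
It will play the role of the imaginary field $h=-2\pi i\varphi/\beta$. Let $\mathcal F_M$ be the Hilbert space of $M$ fermions of each spin on $[0,\beta]$, with fields $\psi_\sigma(x)$ that anticommute with $d_\tau$ and $d_\tau^*$. Fix $\kappa$ with $\kappa^2=2i\Delta$ and put
\[
\sK:=i\Delta(m_\up+m_\dn)-Um_\up m_\dn,\qquad \mathsf w:=e^{-2\pi i(\varphi_\up m_\up+\varphi_\dn m_\dn)} .
\]
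The \emph{transfer matrix} is the operator on $\mathcal F_M$ given by
\begin{equation}\label{eq:T}
T:=\tr\Big[\mathsf w\,:\!\oexp\int_0^\beta\Big(\sK+\kappa\sum_\sigma\big(d_\sigma^*\psi_\sigma(x)+\psi_\sigma^*(x)d_\sigma\big)\Big)dx\!:\Big].
\end{equation}
Here $\tr$ is the trace over the four impurity states. The exponential is ordered with $x$ increasing from right to left, and the colons put every $\psi^*$ to the left of every $\psi$. Since the number of particles is finite, the expansion of $T$ in $\kappa$ is a finite sum of bounded operators.

We use plane waves with momenta in $\Omega_\sigma:=\frac{2\pi}\beta(\Z+\frac12+\varphi_\sigma)$ and annihilation operators $\psi_{k\sigma}$. Set $k^*:=2\pi M/\beta$. The \emph{Fermi sea} $\Psi_0\in\mathcal F_M$ is the normalised Slater determinant filling all momenta in $(0,k^*)$. We also need an auxiliary Hamiltonian, defined as a quadratic form on $\mathcal F_M$:
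\begin{equation}\label{eq:Haux}
\mathcal H:=\sum_\sigma\sum_{k\in\Omega_\sigma}k(k-k^*)\,\psi_{k\sigma}^*\psi_{k\sigma}+\frac{4c}\beta\sum_{K\in\frac{2\pi}\beta(\Z+\varphi_c)}\frac{\eta_K^*\eta_K}K,\qquad \eta_K:=\sum_{p+q=K}\psi_{q\dn}\psi_{p\up}.
\end{equation}
The proof follows the programme below.

\begin{description}[leftmargin=1em]
\item[Step 1] Put $\Theta_n(x):=\frac12+\frac1\pi\arctan\frac x{nc}$ and define the counting functions
\begin{align*}
z_c(k)&:=\frac{\beta k}{2\pi}+\sum_{a=1}^M\Theta_1(k^2-\lambda_a)-\varphi_\up,\\
z_s(\lambda)&:=\sum_{j=1}^{2M}\Theta_1(\lambda-k_j^2)-\sum_{a=1}^M\Theta_2(\lambda-\lambda_a)-\varphi_s .
\end{align*}
Find an \emph{ordered solution} $k_1<\dots<k_{2M}$, $\lambda_1<\dots<\lambda_M$ of the \emph{Bethe equations}
\begin{equation}\label{eq:BE}
z_c(k_j)=j-\tfrac12\quad(1\le j\le2M),\qquad z_s(\lambda_a)=a-\tfrac12\quad(1\le a\le M).
\end{equation}
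\item[Step 2] Construct from it an eigenvector of $T$ with eigenvalue
\begin{equation}\label{eq:Lambda}
\Lambda:=e^{\beta U/4}\,\frac{\mathsf t(\lambda_0)}{\prod_j|k_j-\alpha|^2}+2e^{-\beta U/4}\re\Big[e^{-i\beta\Delta+i\pi\varphi_c}\prod_j\frac{k_j+\bar\alpha}{k_j-\alpha}\Big].
\end{equation}
Here, with $\Pi(\lambda):=\prod_j(k_j^2-\lambda)$ and $Q(\lambda):=\prod_a(\lambda-\lambda_a)$,
\begin{equation}\label{eq:t}
\mathsf t(\lambda):=e^{i\pi\varphi_s}\,\Pi(\lambda+ic)\frac{Q(\lambda-2ic)}{Q(\lambda)}+e^{-i\pi\varphi_s}\,\Pi(\lambda-ic)\frac{Q(\lambda+2ic)}{Q(\lambda)} .
\end{equation}
\item[Step 3] Show that this eigenvector approaches $\Psi_0$ as $M\to\infty$, and deduce that $\Lambda$ determines $Z$.
\item[Step 4] Expand $\log|\Lambda|$, as $M\to\infty$ and then $\beta\to\infty$, up to $o(1/\beta)$.
\end{description}

The equations~\eqref{eq:BE} are a scaling limit of the Lieb--Wu equations of the Hubbard chain~\cite{LW}, for which ordered solutions were constructed by Goldbaum~\cite{Gol}. Likewise, \eqref{eq:Lambda} is a continuum analogue of the eigenvalue of Shastry's transfer matrix~\cite{Sha,MR}. A link between the Hubbard and Anderson models appears in~\cite{OK}. We prove directly everything we need about \eqref{eq:BE} and~\eqref{eq:Lambda}. Apart from textbook facts, we use two outside results, due to Sklyanin and to Stahl, which are stated where they are needed.

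\subsection{Results for Bethe's equations}

Our starting point is the work of Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia~\cite{DKKMT} on the six-vertex model. Their key idea is that the Bethe roots \emph{interlace} with the quantiles of the continuum density, up to a bounded shift of indices. The estimate follows from the monotone structure of the equations, and it remains valid where the density is very small, which is hard to reach by other approaches to condensation such as~\cite{Koz}. In our problem the thermal terms come precisely from such regions.

Three new difficulties arise. There are two families of roots; the function $z_c$ is not monotone; and the kernels have mass one, a borderline case in which the shift obtained in~\cite{DKKMT} grows logarithmically. We nevertheless obtain a uniform bound. Put
\[
N_c(k):=\#\{j:k_j\le k\},\qquad N_s(\lambda):=\#\{a:\lambda_a\le\lambda\},
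\]
and let $P_c,P_s$ be the primitives of $\rho_c,\rho_s$ that vanish at $-\infty$.

\begin{theorem}[Interlacement]\label{thm:inter}
There is an absolute constant $C$ such that, for all $\beta,c>0$, every admissible $\varphi$ and every $M\ge M_0(\beta,c)$, each ordered solution of~\eqref{eq:BE} satisfies
\[
\|N_c-\min(\beta P_c,2M)\|_\infty\le C,\qquad\|N_s-\min(\beta P_s,M)\|_\infty\le C .
\]
\end{theorem}

The next two theorems carry out Steps 1 to 3.

\begin{theorem}[Bethe vectors]\label{thm:vec}
For each ordered solution of~\eqref{eq:BE} with admissible twist, there is a non-zero $\Psi\in\mathcal F_M$ such that $T\Psi=\Lambda\Psi$ and $\mathcal H\Psi=\sum_jk_j(k_j-k^*)\,\Psi$.
\end{theorem}

\begin{theorem}[The Bethe Ansatz gives the partition function]\label{thm:Z}
Fix $\beta,c>0$ and an admissible $\varphi$. For every $M$ large enough, \eqref{eq:BE} has an ordered solution for which $\Psi$ is the ground state of $\mathcal H$. For these solutions and all $U,\Delta>0$ with $U\Delta=c$,
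\[
Z(\beta,-2\pi i\varphi/\beta)=\lim_{M\to\infty}\Big(\frac\xi{eM}\Big)^{4\xi}\Lambda .
\]
\end{theorem}

\paragraph{Organization}
Theorems~\ref{thm:inter}, \ref{thm:vec} and~\ref{thm:Z} are proved in Sections~\ref{sec:inter}, \ref{sec:vec} and~\ref{sec:ident}. Section~\ref{sec:main} performs Step~4 and deduces Theorems~\ref{thm:free} and~\ref{thm:chi}. Appendix~\ref{app:A} collects the explicit functions, and Appendix~\ref{app:B} proves the properties of them that we use.

\section{Proof of Theorem~\ref{thm:inter}}\label{sec:inter}

In this section, $\simeq$, $\lesssim$ and $\gtrsim$ denote relations that hold up to an absolute \emph{additive} constant. The kernels $a_n=\Theta_n'$, $G$ and $R$ and the notation $f^\sharp$ are those of Appendix~\ref{app:A}. Put
\[
p(y):=\tfrac\beta{2\pi}\sqrt{y_+},\qquad p_M:=\min(p,M),\qquad y^*:=(k^*)^2,\qquad w:=a_1*N_s .
\]
Then $w$ increases from $0$ to $M$. Since $a_2=a_1*a_1$, we have
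\[
z_c(k)=\tfrac{\beta k}{2\pi}+w(k^2)-\varphi_\up,\qquad z_s=a_1*(N_c^\sharp-w)-\varphi_s .
\]
We compare $N_s$ with $\bar N:=2G*p_M$, and $w$ with $\bar w:=a_1*\bar N=2R*p_M$. These are increasing and satisfy $\bar N=a_1*(2p_M-\bar w)$. On $(-\infty,y^*]$, the function $R*(p-p_M)$ is $O(M^{-1}\log M)$ for fixed $\beta$ and $c$, and the same holds with $G$ in place of $R$. By Lemma~\ref{lem:rho}, for $M$ large we therefore have $\bar N\simeq\min(\beta P_s,M)$ and
\begin{equation}\label{eq:wbar}
\bar w(k^2)+\tfrac{\beta k}{2\pi}\simeq\beta P_c(k)\quad(|k|\le k^*),\qquad\bar w(y)\simeq M\quad(y\ge y^*).
\end{equation}
Define the two bounded functions
\[
D:=N_s-\bar N,\qquad B:=(N_c^\sharp-w)-(2p_M-\bar w).
\]

\begin{lemma}\label{lem:contact}
\begin{enumerate}[label=\rm(\alph*)]
\item $D$ vanishes at $\pm\infty$, is non-increasing between the points $\lambda_a$, and satisfies $D(\lambda_a\pm)\simeq(a_1*B)(\lambda_a)$.
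\item For each $y$ there is $y_-\le y$ such that $B\gtrsim B(y)$ on $(y_-,y]$ and $-(a_1*D)(y_-)\gtrsim B(y)$.
\item For each $y$, either $B(y)\gtrsim0$, or there is $y_+\ge y$ such that $B\lesssim B(y)$ on $[y,y_+)$ and $-(a_1*D)(y_+)\lesssim B(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) follows from $N_s(\lambda_a\pm)=z_s(\lambda_a)\pm\frac12$.

For the other two, note that $-a_1*D=\bar w-w$. Let $q:=N_c(0)$. On $(-\infty,0]$ we have $z_c'\le\beta/2\pi$, so the roots $k_1,\dots,k_q$ are at least $2\pi/\beta$ apart. The first equation of~\eqref{eq:BE} and $w<M$ give $k_1>-k^*$, hence $q\le M$. On $[0,\infty)$ the function $z_c$ is increasing, so that
\begin{equation}\label{eq:clamp}
N_c(\sqrt y)\simeq\min\big(\max(p+w,q),2M\big)(y),\qquad y\ge0 .
\end{equation}
We now distinguish three ranges of $y$.

If $y\le0$, then $B=\bar w-w$.

If $0\le y\le y^*$, then $p+w\le2M$. By \eqref{eq:wbar} and~\eqref{eq:clamp},
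\[
B(y)\simeq(q-p-w)_+(y)-N_c(-\sqrt y)+\beta P_c(-\sqrt y).
\]
The right-hand side is non-increasing between the points $k_j^2$ with $j\le q$. On either side of such a point, $N_c(-\sqrt y)\simeq j\simeq w-p$. The spacing of the roots gives $q-j\le p$ there, so the first term is $\simeq0$. Thus $B(k_j^2\pm)\simeq(\bar w-w)(k_j^2)$.

If $y\ge y^*$, then $p\ge M\ge q$ and $N_c(-\sqrt y)=0$. Hence $B\simeq\min(p-2M+\bar w,\ \bar w-w)$, and \eqref{eq:wbar} gives $0\lesssim B\lesssim\bar w-w$.

For $y\notin(0,y^*)$, take $y_-=y$, and take $y_+=y$ if $y\le0$. For $y\in(0,y^*)$, let $y_-$ and $y_+$ be the nearest points of $\{0,k_1^2,\dots,k_q^2\}$ to the left and to the right of $y$. If there is none to the right, then $B(y)\gtrsim B(y^*)\gtrsim0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inter}]
Let $A:=\max(\|D\|_\infty,\|B\|_\infty)$. By (b) and (c), $\|B\|_\infty\lesssim\|D\|_\infty$, so $\|D\|_\infty\simeq A$. Since $a_1$ has mass one and is at least $1/(17\pi c)$ on $[-4c,4c]$, we have the following fact.
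\begin{itemize}
\item[$(*)$] If $|f|\le A$ and $(a_1*f)(x)\simeq\pm A$, then the mean of $f$ over every interval of length $c$ in $[x-4c,x+4c]$ is $\simeq\pm A$.
\end{itemize}
Suppose that $A$ is large and that $\sup D\simeq A$. By (a), $(a_1*B)(x_0)\simeq A$ at some spin root $x_0$. By $(*)$, there is $y_0\in[x_0+c,x_0+2c]$ with $B(y_0)\simeq A$. By (b), there is $y_1\le y_0$ such that $B\simeq A$ on $(y_1,y_0]$ and $(a_1*D)(y_1)\simeq-A$. By $(*)$ again, $D(x_1)\simeq-A$ for some $x_1\in(y_1-3c,y_1-2c)$.

Note that $x_1<x_0$. Let $x_2\le x_0$ be the first spin root to the right of $x_1$. By (a), $(a_1*B)(x_2)\simeq-A$. Put $y:=\max(x_2,\min(y_1,x_0))$, which lies in $[x_2,x_2+3c]$. By $(*)$, the mean of $B$ over $[y,y+c]$ is $\simeq-A$. However, either this interval lies in $[y_1,y_0]$, or $y=x_0$. In both cases the mean is $\simeq A$. Hence $A\simeq0$.

The case $\inf D\simeq-A$ is the mirror image, with (c) in place of (b). This proves the bound on $N_s$, and it also gives $w\simeq\bar w$.

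Finally, $N_c-\beta P_c$ vanishes at $-\infty$ and is non-increasing between the roots. It is $\simeq0$ on both sides of each root in $[-k^*,k^*]$, by \eqref{eq:BE} and~\eqref{eq:wbar}. By~\eqref{eq:clamp}, $N_c(k^*)\simeq2M\simeq\beta P_c(k^*)$. So $N_c\simeq\beta P_c$ on $(-\infty,k^*]$, and $N_c\simeq2M$ beyond.
\end{proof}

\section{Proof of Theorem~\ref{thm:vec}}\label{sec:vec}

We use Yang's nested Ansatz~\cite{Yang}, written in matrix product form as in~\cite{AL}. Set $N:=2M$. Repeated spin indices are summed, and $\varepsilon_{\sigma\tau}$ is antisymmetric with $\varepsilon_{\up\dn}=1$.

\subsection{The wave function}

Let $\mathcal P$ be the flip of two copies of $\mathbb C^2$. On singly occupied states, $\mathsf w=\operatorname{diag}(e^{i\pi\varphi_s},e^{-i\pi\varphi_s})$. Consider the XXX transfer matrix on $(\mathbb C^2)^{\otimes N}$,
\begin{equation}\label{eq:XXX}
\mathsf T(\lambda):=\tr_0[\mathsf w_0L_{01}\cdots L_{0N}],\qquad L_{0j}:=k_j^2-\lambda+ic-2ic\,\mathcal P_{0j}.
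\end{equation}

\begin{lemma}\label{lem:XXX}
There is a vector $A\ne0$, with $M$ spins of each kind, such that $\mathsf T(\lambda)A=\mathsf t(\lambda)A$ for all $\lambda$.
\end{lemma}

\begin{proof}
We use Sklyanin's separation of variables~\cite{Skl}, in the following form~\cite{MN}. Assume that $\mathsf w$ is not scalar and that no two zeros of $\Pi$ differ by $0$ or $\pm2ic$. Then a polynomial $\mathsf t$ of degree $N$ with leading coefficient $\tr\mathsf w$ is an eigenvalue of $\mathsf T$ if and only if
\[
\mathsf t(g+ic)\,\mathsf t(g-ic)=\det\mathsf w\;\Pi(g+2ic)\,\Pi(g-2ic)\qquad\text{at every zero $g$ of $\Pi$}.
\]
The ratio of the second term of~\eqref{eq:t} to the first is $e^{2\pi iz_s(\lambda)}$. So $\mathsf t$ is a polynomial by~\eqref{eq:BE}, and it visibly satisfies these relations. The coefficient of $\lambda^{N-1}$ in $\mathsf T$ determines the number of down spins, which is found to be $M$.

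If $\Pi$ has a multiple zero, replace it by $\Pi(\lambda)+\delta\,Q(\lambda+ic)Q(\lambda-ic)$. This keeps $\mathsf t$ polynomial. The two summands are coprime, so the zeros are simple for small $\delta\neq0$. Normalise the leading coefficient and take a limit of unit eigenvectors as $\delta\to0$.
\end{proof}

Consider the algebra generated by symbols $\sZ_\sigma(j)$, $1\le j\le N$, in which monomials with a repeated index $j$ vanish and, for $i\ne j$,
\begin{equation}\label{eq:ZF}
\{\sZ_\sigma(i),\sZ_\tau(j)\}=\varepsilon_{\sigma\tau}J_{ij},\qquad(k_i^2-k_j^2)\,J_{ij}=-ic\,(S_{ij}+S_{ji}).
\end{equation}
Here $S_{ij}:=\varepsilon_{\sigma\tau}\sZ_\sigma(i)\sZ_\tau(j)$ and $J_{ij}:=\frac12(S_{ij}-S_{ji})$. The generators anticommute with $d,d^*,\psi,\psi^*$.

A linear form $\langle\cdot\rangle$ supported in degree $N$ is a family of vectors $A_\pi$, indexed by permutations, with components $\langle\sZ_{\sigma_1}(\pi_1)\cdots\sZ_{\sigma_N}(\pi_N)\rangle$. The relations~\eqref{eq:ZF} say that exchanging the neighbours $i=\pi_l$ and $j=\pi_{l+1}$ multiplies $A_\pi$ by $-\check R_{l,l+1}(k_i^2-k_j^2)$, where
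\[
\check R(x):=\frac{x\mathcal P-2ic}{x-2ic}.
\]
By the Yang--Baxter equation and $\check R(x)\check R(-x)=1$, there is a unique such form with $A_{\rm id}=A$. Moreover, each $A_\pi$ is an eigenvector, with eigenvalue $\mathsf t(\lambda)$, of the matrix $\mathsf T_\pi(\lambda)$ obtained by permuting the $k_j$ in~\eqref{eq:XXX}.

If $\pi_1=j$, then $\mathsf T_\pi(k_j^2+ic)=-2ic\,L_{12}\cdots L_{1N}\mathsf w_1$. The operator $-L_{12}\cdots L_{1N}$, divided by $\prod_{l\neq j}(k_l^2-k_j^2-2ic)$, is the product of exchanges that carries $\sZ(j)$ from the last place to the first. On the other hand, the first equation of~\eqref{eq:BE} gives
\[
\mathsf t(k_j^2+ic)=-e^{i\pi\varphi_c-i\beta k_j}\,\Pi(k_j^2+2ic).
\]
Together, these facts give the cyclicity property
\begin{equation}\label{eq:cyc}
e^{i\beta k_j}\langle\sZ_\sigma(j)\,Y\rangle=e^{2\pi i\varphi_\sigma}\langle Y\,\sZ_\sigma(j)\rangle\qquad\text{for all $Y$ (no sum on $\sigma$).}
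\end{equation}
Put $\sF_\sigma(x):=\sum_je^{ik_jx}\sZ_\sigma(j)$ and define
\[
\Psi:=\Big\langle\oexp\int_0^\beta\psi_\sigma^*(x)\sF_\sigma(x)\,dx\Big\rangle|0\rangle .
\]
Up to a global sign, its wave function for $x_1>\dots>x_N$ is $\langle\sF_{\sigma_1}(x_1)\cdots\sF_{\sigma_N}(x_N)\rangle$. This is a combination of distinct exponentials with coefficients $A_\pi$, so $\Psi\ne0$. By~\eqref{eq:cyc}, it obeys the same boundary conditions as the plane waves with momenta in $\Omega_\sigma$.

Let $\mathsf A$ and $\mathsf B$ be pairs of the form $\mathsf A_\sigma=\sum_ja_j\sZ_\sigma(j)$. We write
\[
S(\mathsf A,\mathsf B):=\varepsilon_{\sigma\tau}\mathsf A_\sigma\mathsf B_\tau,\qquad J(\mathsf A,\mathsf B):=\tfrac12\big(S(\mathsf A,\mathsf B)-S(\mathsf B,\mathsf A)\big).
\]
Then $\{\mathsf A_\sigma,\mathsf B_\tau\}=\varepsilon_{\sigma\tau}J(\mathsf A,\mathsf B)$. In particular, the components of $\mathsf A$ anticommute and have square zero. It follows that $J(\mathsf A,\mathsf B)$ commutes with the components of $\mathsf A$ and of $\mathsf B$.

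\subsection{The action of $\mathcal H$}

Since the $\sF_\sigma(x)$ anticommute, the antisymmetric extension of the wave function is continuous. It therefore lies in the form domain of $\mathcal H$. Away from coinciding positions, it solves the free equation with eigenvalue $\sum_jk_j(k_j-k^*)$.

Its derivative does not jump when two equal spins meet. Suppose that an up spin at $x_1$ meets a down spin at $x_2$. The jump of $(\partial_1-\partial_2)\Psi$ at $x_1=x_2=x$ is obtained by inserting $2J(\sF',\sF)(x)$ in place of $\sF_\up\sF_\dn(x)$. By~\eqref{eq:ZF},
\[
-i\partial_x\,2J(\sF',\sF)=4c\,\sF_\up\sF_\dn .
\]
As a function of $x$, the jump is continuous across the other particles, because $J(\sF',\sF)$ commutes with $\sF$. By~\eqref{eq:cyc}, its Fourier modes lie in $\frac{2\pi}\beta(\Z+\varphi_c)$. So, in the mode of pair momentum $K$, the jump is $4c/K$ times the value of $\Psi$. This is the boundary condition of a contact interaction of strength $4c/K$, which is the second term of~\eqref{eq:Haux}.

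\subsection{The action of $T$}\label{sec:actT}

Each $\psi_\sigma(x)$ in~\eqref{eq:T} inserts $\sF_\sigma(x)$ in the ordered product that defines $\Psi$. Thus
\begin{equation}\label{eq:TPsi}
T\Psi=\Big\langle\tr\Big[\mathsf w\;\oexp\int_0^\beta\big(\sK+\kappa d_\sigma^*\sF_\sigma+\psi_\sigma^*(\sF_\sigma+\kappa d_\sigma)\big)dx\Big]\Big\rangle|0\rangle .
\end{equation}
We make the exponent triangular with respect to the \emph{level}, by which we mean the number of impurity electrons. Define
\[
\sD:=\kappa(\partial-i\alpha)^{-1}\sF,\qquad\sC:=\kappa^{-1}J(\sF,\sD)-\sD_\up\sD_\dn,
\]
where the inverse acts on each exponential separately. Define $\bar\sD$ and $\bar\sC$ in the same way, with $\bar\alpha$ in place of $\alpha$. We need four identities:
\begin{gather}
\{\sF_\sigma,\sD_\tau\}+\kappa\sD_\tau\sD_\sigma=\kappa\varepsilon_{\sigma\tau}\sC,\qquad\text{and the same with bars},\label{eq:i1}\\
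[\sF_\sigma,\sC]=\kappa\,\sC\,\sD_\sigma,\label{eq:i2}\\
(\partial-2i\Delta)\sC=-\kappa S(\sF,\sD),\qquad(\partial-2i\Delta)\bar\sC=-\kappa S(\sF,\bar\sD)+US(\bar\sD,\bar\sD),\label{eq:i3}\\
\bar\sC=\sC+S(\bar\sD,\sD-\bar\sD).\label{eq:i4}
\end{gather}
The first is immediate. Both sides of the second equal $J(\sF,\sD)\sD_\sigma$.

For the third, write $\sD=\sum_j\delta_j\sZ(j)$, so that $\kappa\sF=\sum_ji(k_j-\alpha)\delta_j\sZ(j)$. Symmetrising in the two indices gives
\[
(\partial-2i\Delta)\sC+\kappa S(\sF,\sD)=i\sum_{j\ne l}\delta_j\delta_l\Big[\frac{k_j^2-k_l^2}{4\Delta}J_{jl}+(\Delta-\alpha)\frac{S_{jl}+S_{lj}}2\Big].
\]
By~\eqref{eq:ZF}, this is $(\frac U2+i(\Delta-\alpha))S(\sD,\sD)=0$. With $\bar\alpha$ in place of $\alpha$, the prefactor is $U$.

By~\eqref{eq:i3} and the definitions of $\sD$ and $\bar\sD$, the two sides of~\eqref{eq:i4} have the same image under $\partial-2i\Delta$. This proves~\eqref{eq:i4} when no $k_j+k_l$ equals $2\Delta$. The general case follows by continuity in $\Delta$ at fixed $c$.

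Now let $\sX:=1+\sX_1+\sX_2$, where $\sX_2:=d_\up^*d_\dn^*\sC$, and where $\sX_1$ equals $d_\tau^*\sD_\tau$ on level $0$ and $d_\tau^*\bar\sD_\tau$ on level $1$. The eigenvalues of $\sK$ on the successive levels differ by $i\alpha$ and $i\bar\alpha$. Hence, by~\eqref{eq:i3},
\begin{equation}\label{eq:g1}
\sX'=(\sK+\kappa d_\sigma^*\sF_\sigma)\sX-\sX\sK .
\end{equation}
We claim that, with the level-preserving operator $\sR_\sigma:=\sF_\sigma+\kappa[d_\sigma,\sX_1]$,
\begin{equation}\label{eq:g2}
(\sF_\sigma+\kappa d_\sigma)\sX=\sX(\sR_\sigma+\kappa d_\sigma).
\end{equation}
On levels $0$, $1$ and $2$, the operator $\sR_\sigma$ equals respectively
\begin{equation}\label{eq:blocks}
\sF_\sigma+\kappa\sD_\sigma,\qquad\sF_\sigma+\kappa\bar\sD_\sigma+\kappa\,d_\tau^*d_\sigma(\sD_\tau-\bar\sD_\tau),\qquad\sF_\sigma+\kappa\bar\sD_\sigma .
\end{equation}
The components of~\eqref{eq:g2} that do not raise the level hold by definition. The component $0\to1$ is~\eqref{eq:i1}, and the component $0\to2$ is~\eqref{eq:i2}. The component $1\to2$, applied to the state of spin $\nu$, reads
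\[
\varepsilon_{\tau\nu}\big(\{\sF_\sigma,\bar\sD_\tau\}+\kappa\bar\sD_\tau\bar\sD_\sigma\big)+\kappa\delta_{\sigma\nu}\big(S(\bar\sD,\sD-\bar\sD)+\sC\big)=0 .
\]
This follows from \eqref{eq:i1} and~\eqref{eq:i4}, since $\varepsilon_{\sigma\tau}\varepsilon_{\tau\nu}=-\delta_{\sigma\nu}$.

By \eqref{eq:g1} and~\eqref{eq:g2}, the ordered exponential in~\eqref{eq:TPsi} equals
\[
\sX(\beta)\ \oexp\int_0^\beta\big(\sK+\psi_\sigma^*(\sR_\sigma+\kappa d_\sigma)\big)dx\ \ \sX(0)^{-1}.
\]
Under $\langle\tr[\mathsf w\,\cdot\,]\rangle$, the factor $\sX(\beta)$ may be moved to the right, where it becomes $\sX(0)$. Indeed, the phase in~\eqref{eq:cyc} cancels the one produced by moving $d_\sigma^*$ through $\mathsf w$. The terms $\kappa d_\sigma$ then drop out of the trace, since nothing raises the level.

It remains to read off the three blocks in~\eqref{eq:blocks}. The first multiplies $\sZ(j)$ by $(k_j+\bar\alpha)/(k_j-\alpha)$, and the last by the complex conjugate. They give the second term of~\eqref{eq:Lambda}. The middle block acts on $\sZ(j)$ by the matrix
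\[
\frac{k_j^2-\alpha^2-2ic\,\mathcal P_{0j}}{|k_j-\alpha|^2}=\frac{L_{0j}|_{\lambda=\lambda_0}}{|k_j-\alpha|^2}.
\]
After the trace, it multiplies each $A_\pi$ by $\mathsf T_\pi(\lambda_0)/\prod_j|k_j-\alpha|^2$. This gives the first term of~\eqref{eq:Lambda}.\qed

\section{Proof of Theorem~\ref{thm:Z}}\label{sec:ident}

In this section, constants may depend on $\beta$ and $\varphi$, and in Section~\ref{sec:Z} also on $U$ and $\Delta$. They never depend on $M$.

\subsection{The ground state of $\mathcal H$}

\begin{lemma}\label{lem:gap}
Fix $c_1>0$. For $M$ large and all $c\in[0,c_1]$, the lowest eigenvalue of $\mathcal H$ is simple. The two lowest eigenvalues are continuous in $c$. The normalised ground state $\Psi$ satisfies
\[
1-|\langle\Psi,\Psi_0\rangle|^2\le Cc\,M^{-1/2}\log M .
\]
\end{lemma}

\begin{proof}
Rescale so that $\beta=2\pi$, and put $\epsilon(k):=|k(k-M)|$. For each mode $(k,\sigma)$, let $b_k$ be $\psi_{k\sigma}^*$ if the mode is filled in $\Psi_0$, and $\psi_{k\sigma}$ otherwise. Up to a constant, the first term of $\mathcal H$ is $\mathcal E:=\sum\epsilon(k)b_k^*b_k$. Its kernel is spanned by $\Psi_0$, and $\epsilon(k)\ge M/8$. Also,
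\[
\sum_k\frac1{\epsilon(k)}\le\frac{C\log M}M,\qquad\sum_{|k|\ge|K|/2}\frac1{\epsilon(k)}\le\frac C{|K|}\quad(|K|>4M).
\]
If $\|A_k\|\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big\|\sum_{k\in I}A_kb_k\phi\Big\|^2\le\Big(\sum_{k\in I}\frac1{\epsilon(k)}\Big)\langle\phi,\mathcal E\phi\rangle .
\end{equation}
Write $\eta_K=\eta_K^o+\eta_K'$, where $\eta_K^o$ collects the $n_K$ terms in which both modes are filled. Then $n_K=0$ unless $0<K<2M$, and $\sum_Kn_K/K\le CM$.

Both $\eta_K'$ and $(\eta_K^o)^*$ have the form in~\eqref{eq:CS}. For $|K|>4M$, one may take $I=\{|k|\ge|K|/2\}$. Moreover, $[(\eta_K^o)^*,\eta_K^o]$ differs from $n_K$ by at most $\sum b_k^*b_k\le8\mathcal E/M$. With $\mu:=M^{-1}\log^2M$, we obtain
\[
\sum_K\frac1{|K|}\Big(\|\eta_K'\phi\|^2+\big|\|\eta_K^o\phi\|^2-n_K\|\phi\|^2\big|\Big)\le C\mu\,\langle\phi,\mathcal E\phi\rangle .
\]
By Cauchy--Schwarz, the cross terms between $\eta^o$ and $\eta'$ are at most $C\sqrt\mu\,\langle\phi,(\mathcal E+M)\phi\rangle$. Therefore $\mathcal H=\text{const}+\mathcal E+W$, where $W$ is linear in $c$ and
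\[
\pm W\le Cc\sqrt\mu\,(\mathcal E+M).
\]
The min--max principle gives the statements about the eigenvalues, as well as $\langle\Psi,\mathcal E\Psi\rangle\le Cc\sqrt\mu\,M$. The last claim follows.
\end{proof}

\subsection{Existence of the Bethe roots}

As in~\cite{YY,DKKMT}, we identify the Bethe state by deformation from an explicit point. Fix $M$ as in Lemma~\ref{lem:gap} and let $c$ vary in $(0,c_1]$.

For $c$ in a compact subset of $(0,c_1]$, the ordered solutions form a compact set. Indeed, the $k_j$ are bounded because $z_c(k)-\beta k/2\pi$ is. If $\lambda_M\to+\infty$, then $z_s(\lambda_M)\ge M+\frac12-\varphi_s-o(1)$. If $\lambda_1\to-\infty$, then $z_s(\lambda_1)\le o(1)$. Both contradict~\eqref{eq:BE}. Finally, roots of the same family cannot collide, since $z_c$ and $z_s$ are uniformly Lipschitz.

By Theorem~\ref{thm:vec}, the continuous function $\sum_jk_j(k_j-k^*)$ of a solution takes its values in the spectrum of $\mathcal H$. Let $\mathcal G$ be the set of solutions for which it is the lowest eigenvalue. By Lemma~\ref{lem:gap}, $\mathcal G$ is open and closed in the set of all ordered solutions. So the Brouwer degree of~\eqref{eq:BE} around the section $\mathcal G_c$ does not depend on $c$. It suffices to show that, for small $c$, the set $\mathcal G_c$ is a single non-degenerate solution.

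Write $\lambda_a=k_{2a}^2+c\mu_a$. In the variables $(k_j,\mu_a)$, the equations extend smoothly to $c=0$ near the point
\begin{equation}\label{eq:c0}
k_{2a-1}=\tfrac{2\pi}\beta(a-\tfrac12+\varphi_\up),\qquad k_{2a}=\tfrac{2\pi}\beta(a-\tfrac12+\varphi_\dn),\qquad\tfrac12+\tfrac1\pi\arctan\mu_a=\varphi_s .
\end{equation}
This point solves them at $c=0$, with a triangular invertible Jacobian. The implicit function theorem gives a unique nearby solution for small $c$. Its energy tends to that of $\Psi_0$, so it belongs to $\mathcal G_c$.

Conversely, take any solutions in $\mathcal G_c$ with $c\to0$. After normalisation, $\Psi\to\Psi_0$ by Lemma~\ref{lem:gap}. On $\{x_1>\dots>x_N\}$ we have $\sum_l(-i\partial_l)^n\Psi=(\sum_jk_j^n)\Psi$ for every $n$. Passing to the limit in distributions shows that the $k_j$ converge to the values~\eqref{eq:c0}. The equation for $k_{2a}$ then gives
\[
\sum_b\Theta_1(k_{2a}^2-\lambda_b)\longrightarrow a-\varphi_s\notin\Z .
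\]
So some spin root lies within $O(c)$ of $k_{2a}^2$. This holds for each of the $M$ values of $a$, so that root is $\lambda_a$, and $\mu_a$ converges to the value~\eqref{eq:c0}. By local uniqueness, our solutions coincide with the one found above. This proves the first assertion of Theorem~\ref{thm:Z}.

\subsection{The partition function}\label{sec:Z}

\paragraph{The Hamiltonian side}
Let $h=-2\pi i\varphi/\beta$ with $|\varphi_\sigma|<\frac18$. Dyson's expansion and Wick's theorem give
\begin{equation}\label{eq:Dyson}
\frac{\Tr e^{-\beta H}}{\Tr e^{-\beta H}|_{U=0}}=\sum_{n\ge0}\frac{(-U)^n}{n!}\int_{[0,\beta]^n}\prod_\sigma\det\big[g_\sigma(x_i-x_j)\big]_{i,j\le n}\,dx .
\end{equation}
Here $g_\sigma$ has Fourier coefficients $(i\omega-h_\sigma+\Sigma(\omega))^{-1}$, and $g_\sigma(0)$ is the mean of its two one-sided limits. These coefficients equal $1/(i\omega)+O(\omega^{-2})$ uniformly along the wide-band limit. So $g_\sigma$ converges uniformly. Up to a factor $e^{-2\pi i\varphi_\sigma x/\beta}$, which drops out of the determinants, its limit is
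\begin{equation}\label{eq:g}
\frac1\beta\sum_{k\in\Omega_\sigma}\frac{e^{ikx}}{i(k+\Delta\sgn k)} .
\end{equation}
At $U=0$, the field multiplies the trace by a factor that tends to $\prod_\sigma\prod_{\omega>0}(1+h_\sigma^2/(\omega+\Delta)^2)$.

By H\"older's inequality for traces, the ratio in~\eqref{eq:Z} is bounded by $e^{\beta(|U|+|h_\up|+|h_\dn|)}$ for all complex $U$ and $h$. By Vitali's theorem, it converges locally uniformly to an entire function. We conclude that $Z$ is the product of
\begin{equation}\label{eq:Zfree}
\prod_\sigma\frac{2\pi(\xi/e)^{2\xi}}{\Gamma(\frac12+\xi+\varphi_\sigma)\Gamma(\frac12+\xi-\varphi_\sigma)}
\end{equation}
and of the series~\eqref{eq:Dyson} with kernel~\eqref{eq:g}. This formula shows that $Z$ is invariant under $h_\up\leftrightarrow h_\dn$ and under $h\mapsto-h$.

\paragraph{The transfer matrix side}
At $U=0$, the operator $T$ factorises over the two spins. Consider one factor, with the more general choice $\sK=(i\Delta+b(x))m_\sigma$, and apply it to a Slater determinant. The computation of Section~\ref{sec:actT} applies, with anticommuting generators and with
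\[
\sX=1+d^*\sD,\qquad\sD=\kappa(\partial-i\Delta-b)^{-1}\sF,
\]
where $\partial$ has spectrum $i\Omega_\sigma$. Both diagonal blocks equal $\sF+\kappa\sD$. So this factor is
\begin{equation}\label{eq:gauss}
2\cosh\Big(\tfrac12\int_0^\beta(i\Delta+b)-i\pi\varphi_\sigma\Big)\ {\bigwedge}^{\!M}\big(1+\kappa^2(\partial-i\Delta-b)^{-1}\big).
\end{equation}
If the inverse does not exist, the formula is understood by continuity.

For $b=0$, this operator is diagonal in plane waves, and each occupied mode contributes $(k+\Delta)/(k-\Delta)$. By Stirling's formula, its norm is $O(M^{2\xi})$, for any twist. By the reflection formula for $\Gamma$, the quantity $(\xi/eM)^{4\xi}\langle\Psi_0,T\Psi_0\rangle$ at $U=0$ converges to~\eqref{eq:Zfree}.

Let $\mathsf P$ be the projection on the momenta in $(0,k^*)$. The expectation of~\eqref{eq:gauss} in the Fermi sea is the hyperbolic cosine times the determinant of $1+\kappa^2\mathsf P(\partial-i\Delta-b)^{-1}\mathsf P$. Its logarithmic derivative with respect to $b(x)$ is
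\[
-(\partial-i\Delta-b+\kappa^2\mathsf P)^{-1}(x,x),
\]
with the same convention on the diagonal. Indeed, the cosine gives this expression with $\mathsf P=0$, and the determinant gives the difference by the resolvent identity. Differentiating repeatedly at $b=0$ shows that insertions of $m_\sigma$ obey Wick's rule, with kernel $-(\partial-i\Delta+2i\Delta\mathsf P)^{-1}$.

Hence $\langle\Psi_0,T\Psi_0\rangle$, divided by its value at $U=0$, is the series~\eqref{eq:Dyson} with this inverse in place of $g_\sigma$. The inverse differs from~\eqref{eq:g} only in the modes $k>k^*$, by $O(k^{-2})$. So each coefficient of the series converges to the corresponding one for $Z$.

It remains to bound $T$ when $U\neq0$. The operator $4m_\up m_\dn$ is the parity of the level. Inserting it at $n$ points flips the sign of $\kappa$ on alternate intervals, and multiplies $\mathsf w$ by the $n$-th power of the parity. The sign changes are undone by conjugating with the unitary map that multiplies $\psi_\sigma(x)$ by the corresponding sign function. The change in $\mathsf w$ shifts both twists by $n/2$, up to a phase. So the $n$-th term of the expansion of $T$ in $U$ has norm at most $CM^{4\xi}(\beta U/4)^n/n!$.

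This gives $(\xi/eM)^{4\xi}\langle\Psi_0,T\Psi_0\rangle\to Z$ by dominated convergence, and also $\|T\|\le CM^{4\xi}$. For the solutions in $\mathcal G_c$, Lemma~\ref{lem:gap} then yields $\Lambda-\langle\Psi_0,T\Psi_0\rangle=o(M^{4\xi})$.\qed

\section{Proof of Theorems~\ref{thm:free} and~\ref{thm:chi}}\label{sec:main}

Both theorems will follow from the next statement. In this section, constants may depend on $U$ and $\Delta$ but not on $\beta$.

\begin{proposition}\label{prop:main}
For every admissible $\varphi$, as $\beta\to\infty$,
\[
\log|Z(\beta,-2\pi i\varphi/\beta)|=-\beta E+\frac\pi{\Delta\beta}\Big[X_s\big(\tfrac16-\varphi_s^2\big)+X_c\big(\tfrac16-\varphi_c^2\big)\Big]+o\big(\tfrac1\beta\big).
\]
\end{proposition}

We describe the roots by sawtooth functions, as de Vega and Woynarovich do in~\cite{dVW}, and evaluate the correction by a sum rule. This sum rule is a real-axis counterpart of the dilogarithm argument of~\cite{KBP,DdV}.

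\subsection{Removing the cut-off}

Fix $\beta$ and take the solutions given by Theorem~\ref{thm:Z}. By Theorem~\ref{thm:inter}, along a subsequence of values of $M$, the functions $N_c$ and $N_s$ converge to integer-valued non-decreasing functions, which we denote by the same letters. The differences $D_c:=N_c-\beta P_c$ and $D_s:=N_s-\beta P_s$ are bounded by $C$. By dominated convergence and~\eqref{eq:cBE}, the counting functions converge locally uniformly, with their derivatives, to
\[
z_c(k)=\beta P_c(k)+(a_1*D_s)(k^2)-\varphi_\up,\qquad z_s=\beta P_s+a_1*D_c^\sharp-a_2*D_s-\varphi_s .
\]
Define the \emph{remainders} $r_c:=N_c-z_c$ and $r_s:=N_s-z_s$. They are bounded uniformly in $\beta$. Roots cannot merge in the limit, so each remainder jumps from $-\frac12$ to $\frac12$ at each of its roots. Therefore, in both families,
\begin{equation}\label{eq:sq}
r^2\text{ is continuous and }(r^2)'=-2rz' .
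\end{equation}
For $\lambda$ very negative, Theorem~\ref{thm:inter} gives $z_s(\lambda)<\frac12$ uniformly in $M$. So no spin root escapes to $-\infty$, and $r_s(-\infty)=\varphi_s$.

Since $D_c^\sharp=r_c^\sharp$, inverting $\delta+a_2$ gives
\begin{align}
D_s&=(\delta-R)*(r_s-\varphi_s)+G*r_c^\sharp,\label{eq:Ds}\\
z_s&=\beta P_s-R*r_s+G*r_c^\sharp-\tfrac12\varphi_s,\label{eq:zs}\\
z_c(k)&=\beta P_c(k)+(G*r_s+R*r_c^\sharp)(k^2)-\tfrac12\varphi_c .\label{eq:zc}
\end{align}
For $y>0$ we put $r_\pm(y):=\pm r_c(\pm\sqrt y)$, and we put $r_\pm(y):=0$ for $y\le0$. Thus $r_c^\sharp=r_++r_-$.

\begin{lemma}\label{lem:osc}
As $\beta\to\infty$, the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item In the weak-$*$ topology of $L^\infty$, $r_s\to0$ and $r_s^2\to\frac1{12}$ on $\R$, while $r_\pm\to0$ and $r_\pm^2\to\frac1{12}$ on $(0,\infty)$.
\item Uniformly for $0\le y\le\log^2\beta$,
\[
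|R*r_+|+|R'*r_+|\le C\beta^{-1/8},\qquad|G*r_s|+|G'*r_s|\le C\beta^{-1/8}+o(1)\,e^{-\pi y/2c}.
\]
\item Let $\zeta$ be smooth, compactly supported and equal to $1$ near $0$. If $\lambda_0$ is not a root, then
\[
\pv\int\frac{\zeta(\lambda-\lambda_0)}{\lambda-\lambda_0}\,r_s(\lambda)\,d\lambda=-\log|2\cos\pi z_s(\lambda_0)|+O(\beta^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\saw$ be the $1$-periodic function equal to $-x$ on $(-\frac12,\frac12)$. Between two consecutive roots, $r=\saw(z)$ provided that $z$ is increasing there. By interlacement, every interval on which $\beta P$ increases by more than $2C$ contains a root.

By \eqref{eq:zs} and~\eqref{eq:zc}, $z/\beta\to P$ locally uniformly with all derivatives, in both families. Since $\rho_c,\rho_s>0$, we have $r=\saw(z)$ on any fixed compact set when $\beta$ is large. Item (i) follows by taking $z$ as the variable of integration.

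On $[0,\beta^{1/8}]$ we have $z_s'\ge\beta^{15/16}/C$ and $|z_s''|\le C\beta$. On $[0,\beta^{1/16}]$ we have $z_c'\ge\beta/C$ and $|z_c''|\le C\beta$. So $r=\saw(z)$ on these ranges too. Since $\saw$ has a bounded primitive, an integration by parts gives
\[
\Big|\int_Ir_s\Big|+\Big|\int_Ir_+\Big|\le C\beta^{-1/2}\qquad\text{for all intervals }I\subset[0,\beta^{1/8}].
\]
This controls the contribution of $[0,\beta^{1/8}]$ to the convolutions in (ii). The contribution of $(\beta^{1/8},\infty)$ is $O(\beta^{-1/8})$, by the decay of the kernels. The contribution of $(-\infty,0)$ to $G*r_s$ is $o(1)e^{-\pi y/2c}$. This follows from (i), because the functions $e^{\pi y/2c}G(y-\cdot)$, $y\ge0$, are precompact in $L^1(-\infty,0)$. The same holds for $G'$.

For (iii), put $b:=z_s(\lambda_0)$ and substitute $x=(z_s(\lambda)-b)/\beta$. The integral becomes
\[
\pv\int\tilde\zeta(x)\saw(b+\beta x)\,\frac{dx}x,
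\]
where $\tilde\zeta(0)=1$, and where the support and the derivatives of $\tilde\zeta$ are bounded uniformly in $\beta$. Replacing $\tilde\zeta$ by $1$ costs $O(\beta^{-2})$, by two integrations by parts. Finally, the Fourier series of $\saw$ gives
\[
\pv\int\saw(b+x)\,\frac{dx}x=\sum_{n\ge1}\frac{(-1)^n}n\cos2\pi nb=-\log|2\cos\pi b| .\qedhere
\]
\end{proof}

Assume for now that $\lambda_0$ is not a root of the limiting system. Note that $|\Pi(\lambda_0+ic)|=\prod_j|k_j-\alpha||k_j+\bar\alpha|$. So, at finite $M$, formula~\eqref{eq:Lambda} reads
\[
|\Lambda|=e^{\beta U/4+\int\ell_c\,dN_c}\big(\Xi+O(e^{-\beta U/2})\big),\qquad\Xi:=|2\cos\pi z_s(\lambda_0)|\,e^{\int\ell_s\,dN_s}.
\]
We compare $N_c$ and $N_s$ with the functions in Theorem~\ref{thm:inter}, and use~\eqref{eq:bulk}. Since $\ell_c'$ and $\ell_s'$ are integrable at infinity, Theorem~\ref{thm:Z} gives, in the limit $M\to\infty$,
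\[
\log|Z|=-\beta E+\mathcal D+\log\big(1+O(e^{-\beta U/2}/\Xi)\big),
\]
where
\[
\mathcal D:=\log|2\cos\pi z_s(\lambda_0)|-\pv\int\ell_s'D_s-\int\ell_c'D_c .
\]
Insert \eqref{eq:Ds} and $D_c(k)=r_c(k)+(a_1*D_s)(k^2)+\text{const}$, and move the convolutions onto $\ell_s$ and $\ell_c$. Constants do not contribute, and the two integrals become
\[
\pv\int f_s'\,r_s+\int f_c'\,r_c,
\]
with the functions $f_s,f_c$ of~\eqref{eq:f}. The function $f_s'$ has a simple pole of residue $-1$ at $\lambda_0$. We define smooth functions $\gamma_s$ and $\gamma_c$ by
\begin{equation}\label{eq:gamma}
f_s'(\lambda)=-\frac{\zeta(\lambda-\lambda_0)}{\lambda-\lambda_0}+\gamma_s(\lambda)\rho_s(\lambda),\qquad f_c'=\gamma_c\,\rho_c .
\end{equation}
By Lemma~\ref{lem:osc}(iii), the pole cancels the cosine. In particular $\mathcal D=O(1)$, so that $\log\Xi=\beta\int\ell_s\rho_s+O(1)$ is bounded below. We obtain
\begin{equation}\label{eq:I}
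\log|Z|=-\beta E-\frac{\mathcal I}\beta+O(\beta^{-2}),\qquad\mathcal I:=\beta\int\gamma_s\rho_sr_s+\beta\int\gamma_c\rho_cr_c .
\end{equation}
The roots depend on $U$ and $\Delta$ only through $c$. The error term is locally uniform in $\Delta$ at fixed $c$, and the other terms are continuous. So~\eqref{eq:I} also holds when $\lambda_0$ is a root.

\subsection{The sum rule}

Write $\gamma_\pm(y):=\gamma_c(\pm\sqrt{y_+})$. For $a,b\in\{s,+,-\}$ and $V\in\{G,R\}$, put
\[
[a,b]_V:=\iint\big(\gamma_a(x)-\gamma_b(y)\big)V'(x-y)\,r_a(x)r_b(y)\,dx\,dy .
\]
Put also
\[
\mathcal Q_a:=\tfrac12\int r_a^2\,d\gamma_a+\tfrac12[a,a]_R=\int\Big(\tfrac12r_a(t)^2+\iint_{y<t<x}R'(x-y)\,r_a(x)r_a(y)\,dx\,dy\Big)d\gamma_a(t).
\]
The kernel $R'(x-y)$ is integrable on $\{y<t<x\}$, with integral $-\frac14$. So the bracket is bounded. Moreover,
\begin{equation}\label{eq:quarter}
\text{the bracket is close to $\tfrac14\varrho^2$ if $r_a$ is close to a constant $\varrho$ on a long interval centred at $t$.}
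\end{equation}

Suppose first that $\gamma_s$ and $\gamma_c$ are arbitrary compactly supported Lipschitz functions. Use \eqref{eq:zs} and~\eqref{eq:zc} to express $\beta\rho_s$ and $\beta\rho_c$ in $\mathcal I$. By~\eqref{eq:sq}, $\int\gamma z'r=\frac12\int r^2d\gamma$. Since $G'$ and $R'$ are odd, the other terms group into the quantities $[a,b]_V$. This gives the exact identity
\begin{equation}\label{eq:sum}
\mathcal I=\mathcal Q_s-\mathcal Q_-+\tfrac12\int r_+^2\,d\gamma_+-\tfrac12[+,+]_R-[+,-]_R-[s,+]_G-[s,-]_G .
\end{equation}

The functions~\eqref{eq:gamma} are not compactly supported. By Lemma~\ref{lem:gamma}, they have bounded variation, $\gamma_s$ and $\gamma_+$ vanish at $+\infty$, and $\gamma_s-\gamma_+\in L^1(0,\infty)$. On the other hand,
\[
\gamma_s(-\infty)=\frac{4\pi X_s}\Delta=:\gamma_s^*,\qquad\gamma_-(+\infty)=\frac{4\pi X_c}\Delta=:\gamma_c^* .
\]
We first modify $\gamma_-$ in a region where $\rho_c$ is negligible.

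\paragraph{A window without roots}
By Lemma~\ref{lem:rho}, $\beta P_c(-\sqrt{c\log\beta})\to0$. By interlacement, the number of negative roots with $k_j^2\ge c\log\beta$ is therefore bounded. So there is $Y\in[c\log\beta,C\log\beta]$ such that $N_c(-\sqrt y)$ is constant on $[Y,4Y]$. Call its value $q$. It is a non-negative integer, which may depend on $\beta$ but is bounded.

By \eqref{eq:zc} and Lemma~\ref{lem:osc}(ii), the bounded function $\tilde r:=r_-+\varphi_c+2q$ satisfies $\tilde r=R*\tilde r+o(1)$ on $[Y,4Y]$. Since $\|R\|_1=\frac12$ and $Y\to\infty$, iterating this relation on nested intervals gives
\begin{equation}\label{eq:window}
r_-=-(\varphi_c+2q)+o(1)\qquad\text{uniformly on }[\tfrac32Y,\tfrac72Y].
\end{equation}
Let $\theta_0$ be smooth and non-increasing, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Put $\theta:=\theta_0(\cdot/Y)$. We replace $\gamma_-$ by
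\[
\tilde\gamma_-:=\theta\gamma_-+(1-\theta)\gamma_s .
\]
This changes $\mathcal I$ by $O(\beta P_c(-\sqrt Y))=o(1)$.

\paragraph{Passing to the limit}
For fixed $\beta$, multiply $\gamma_s,\gamma_+,\tilde\gamma_-$ by $\theta_0(|\cdot|/Y')$, apply~\eqref{eq:sum}, and let $Y'\to\infty$. The cut-off at $+\infty$ leaves no trace. Indeed, the three functions converge there in total variation, and their differences converge in $L^1$. The cut-off of $\gamma_s$ at $-\infty$ contributes $\frac14\varphi_s^2\gamma_s^*$, by \eqref{eq:quarter} and $r_s(-\infty)=\varphi_s$. So \eqref{eq:sum} holds for $\gamma_s,\gamma_+,\tilde\gamma_-$, with this extra term on the right-hand side.

Now let $\beta\to\infty$. By Lemma~\ref{lem:osc}(i), the integral of $r_a(x)r_b(y)$ against any fixed integrable kernel tends to $0$. This applies to $[s,s]_R$, $[+,+]_R$ and $[s,+]_G$.

In $[+,-]_R$ and $[s,-]_G$, write $\tilde\gamma_-=\gamma_s+\theta(\gamma_--\gamma_s)$. The first summand gives fixed integrable kernels. The second contributes at most
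\[
C\int_0^{3Y}\big(|R'*r_+|+|G'*r_s|\big),
\]
which tends to $0$ by Lemma~\ref{lem:osc}(ii).

For the remaining terms, Lemma~\ref{lem:osc}(i) gives
\[
\mathcal Q_s\to-\frac{\gamma_s^*}{24},\qquad\frac12\int r_+^2\,d\gamma_+\to-\frac{\gamma_c(0)}{24}.
\]
Also, $d\tilde\gamma_-=d\gamma_-+\gamma_c^*\,d\theta+o(1)$ in total variation. By Lemma~\ref{lem:osc}(i), \eqref{eq:quarter} and~\eqref{eq:window},
\[
\mathcal Q_-=\frac{\gamma_c^*-\gamma_c(0)}{24}-\frac{\gamma_c^*}4(\varphi_c+2q)^2+o(1).
\]
Altogether,
\begin{equation}\label{eq:Ifinal}
\mathcal I=\frac\pi\Delta\Big[X_s\big(\varphi_s^2-\tfrac16\big)+X_c\big((\varphi_c+2q)^2-\tfrac16\big)\Big]+o(1).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
In view of \eqref{eq:I} and~\eqref{eq:Ifinal}, it remains to show that $q=0$. The twist $(-\varphi_\dn,-\varphi_\up)$ is admissible, has the same $\varphi_s$ and the opposite $\varphi_c$, and gives the same value of $Z$. Let $q'\ge0$ be the integer attached to it. Since $X_c>0$,
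\[
o(1)=(\varphi_c+2q)^2-(-\varphi_c+2q')^2=4(q+q')(q-q'+\varphi_c).
\]
As $0<|\varphi_c|<\frac14$, this forces $q=q'=0$ for $\beta$ large.
\end{proof}

\subsection{From imaginary fields to zero field}

We use Stahl's theorem~\cite{Sta}: if $A$ and $B$ are Hermitian matrices, then $\Tr e^{A+tB}=\int e^{tx}\,d\nu(x)$ for a positive measure $\nu$ supported in the convex hull of the spectrum of $B$.

\begin{proof}[Proof of Theorems~\ref{thm:free} and~\ref{thm:chi}]
Fix an admissible $\varphi$. Apply Stahl's theorem with $A=-\beta H|_{h=0}$ and $B=-2\pi\sum_\sigma\varphi_\sigma m_\sigma$, and take the wide-band limit. Since $Z$ is even in $h$,
\[
\phi(t):=\frac{Z(\beta,-2\pi it\varphi/\beta)}{Z(\beta,0)}=\int\cos(tx)\,d\nu_\beta(x)
\]
for a probability measure $\nu_\beta$ on $[-\frac\pi4,\frac\pi4]$. In particular, $\phi(t)\in[\frac12,1]$ for $t\in[0,1]$. Put
\[
v:=\int x^2\,d\nu_\beta,\qquad b:=\frac\pi\Delta\big(X_s\varphi_s^2+X_c\varphi_c^2\big).
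\]
For each fixed $t\in(0,1]$, Proposition~\ref{prop:main} gives
\begin{equation}\label{eq:half}
\beta\big(\log\phi(t/2)-\log\phi(t)\big)\longrightarrow\tfrac34bt^2 .
\end{equation}
Since $\phi(\frac12)-\phi(1)\ge v/C$, it follows that $v=O(1/\beta)$. Hence, uniformly in $t\in[0,1]$,
\[
\log\phi(t)=-\tfrac12vt^2+O(t^4/\beta).
\]
So $\log Z(\beta,0)$ differs from $\log Z(\beta,-2\pi it\varphi/\beta)$ by $O(t^2/\beta)$. Applying Proposition~\ref{prop:main} to $t\varphi$, and then letting $t\to0$, proves Theorem~\ref{thm:free}.

Inserting the same expansion in~\eqref{eq:half}, and letting $t\to0$, gives $\beta v\to2b$. This means that
\[
\frac1\beta\sum_{\sigma,\tau}\varphi_\sigma\varphi_\tau\,\partial_{h_\sigma}\partial_{h_\tau}\log Z(\beta,0)=\frac{\beta v}{4\pi^2}\longrightarrow\frac{X_s\varphi_s^2+X_c\varphi_c^2}{2\pi\Delta}.
\]
Both sides are quadratic forms in $\varphi$, and the admissible twists form an open set. So the convergence holds for all $\varphi$. The choices $(\frac12,-\frac12)$ and $(1,1)$ give Theorem~\ref{thm:chi}.
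\end{proof}

\begin{rem}
As a check, expanding our formulae at small $u$ gives $X_s=1+u+O(u^2)$, $X_c=1-u+O(u^2)$ and
\[
E=-\Big(\frac14-\frac{7\zeta(3)}{4\pi^2}\Big)\frac{U^2}{\pi\Delta}+o(U^2),
\]
where $\zeta(3)$ is Ap\'ery's constant. These agree with the perturbative values of~\cite{Yam}.
\end{rem}

\appendix

\section{Formulae for the different functions}\label{app:A}

We write $\widehat f(t)=\int e^{-itx}f(x)\,dx$, and $\delta$ for the Dirac mass. The kernels are
\begin{align*}
a_n(x)&=\frac1\pi\frac{nc}{x^2+n^2c^2},&\widehat a_n(t)&=e^{-nc|t|},\\
G(x)&=\frac1{4c\cosh(\pi x/2c)},&\widehat G(t)&=\frac1{2\cosh ct},\\
R&=G*a_1,&\widehat R(t)&=\frac1{1+e^{2c|t|}} .
\end{align*}
Both $G$ and $R$ are even and positive, with mass $\frac12$, and $R^{(j)}(x)=O(|x|^{-2-j})$. Moreover, $(\delta+a_2)*(\delta-R)=\delta$ and $(\delta-R)*a_1=G$.

For a function $f$ of $k$, put $f^\sharp(y):=f(\sqrt y)-f(-\sqrt y)$ if $y>0$, and $f^\sharp(y):=0$ otherwise. The continuum Bethe equations are
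\begin{equation}\label{eq:cBE}
P_c(k)=\frac k{2\pi}+(a_1*P_s)(k^2),\qquad P_s=a_1*P_c^\sharp-a_2*P_s .
\end{equation}
They are solved by
\[
P_s=\frac1\pi\,G*\sqrt{y_+},\qquad P_c(k)=\frac k{2\pi}+\frac1\pi\big(R*\sqrt{y_+}\big)(k^2).
\]
The densities $\rho_s=P_s'$ and $\rho_c=P_c'$ are smooth and satisfy
\begin{gather}
\rho_s(\lambda)=\frac1{2\pi}\int_\R G(\lambda-k^2)\,dk,\qquad\rho_c(k)+\rho_c(-k)=\frac1\pi,\nonumber\\
\rho_c(-k)=\frac k\pi\int_\R\frac{dx}{4c\sinh(\pi(k^2+x^2)/2c)}\qquad(k>0).\label{eq:rhoc}
\end{gather}
The last formula is proved in Lemma~\ref{lem:rho}. The functions entering the eigenvalue are
\[
\ell_c(k):=\log\Big|\frac{k+\bar\alpha}{k-\alpha}\Big|,\qquad\ell_s(\lambda):=\log\Big|\frac{\lambda-\lambda_0+2ic}{\lambda-\lambda_0}\Big| .
\]
The first is odd, with $\ell_c'(k)=2\re\frac\alpha{\alpha^2-k^2}$. With $\tilde\ell(y):=\ell_c(\sqrt{y_+})$, we also set
\begin{equation}\label{eq:f}
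f_s:=(\delta-R)*\ell_s+2G*\tilde\ell,\qquad f_c(k):=\ell_c(k)+(G*\ell_s+2R*\tilde\ell)(k^2).
\end{equation}
Finally, $\rho_c(k)=\frac1\pi-\rho_c(-k)$ and an elementary integration of $\ell_c$ give, as $M\to\infty$,
\begin{equation}\label{eq:bulk}
\int\ell_c\,d\min(\beta P_c,2M)=4\xi\log\frac{eM}\xi-\beta\Big[\frac U2+\frac2\pi\re\Big(\alpha\log\frac\alpha\Delta\Big)+2\int_0^\infty\ell_c(k)\rho_c(-k)\,dk\Big]+o(1).
\end{equation}

\section{Analysis of the continuum Bethe equations}\label{app:B}

Since $1-2\widehat R(t)=\tanh c|t|$, the Fourier transform gives
\[
(\delta-2R)*\pv\frac1y=\pv\frac\pi{2c\sinh(\pi y/2c)} .
\]
Let $\Phi$ be analytic off $(-\infty,0]$, with $\Phi'(y)=\frac1{2\pi}\int_\R\frac{\mu(x)\,dx}{y+x^2}$ for a real, bounded and smooth function $\mu$. Write $\re\Phi$ for the real part of its boundary values on $\R$. Then, for $y>0$,
\begin{equation}\label{eq:stieltjes}
\frac d{dy}(\delta-2R)*\re\Phi=\int_\R\frac{\mu(x)\,dx}{4c\sinh(\pi(y+x^2)/2c)} .
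\end{equation}

\begin{lemma}\label{lem:rho}
Formula~\eqref{eq:rhoc} holds. The densities $\rho_c,\rho_s$ are positive and have bounded derivatives. On $[0,\infty)$ we have $\rho_c\ge\frac1{2\pi}$ and $\rho_s(\lambda)\ge(1+\lambda)^{-1/2}/C$. Moreover, $0<P_c(-\sqrt y)\le Ce^{-\pi y/2c}$, and $P_s(y)-\sqrt y/2\pi\to0$ as $y\to\infty$.
\end{lemma}

\begin{proof}
We have $P_c(-\sqrt y)=-\frac1{2\pi}(\delta-2R)*\sqrt{y_+}$. This tends to $0$ as $y\to\infty$, because $2R$ is even, has mass one and decays like $x^{-2}$. The same reasoning applies to $P_s$. Applying~\eqref{eq:stieltjes} to $\Phi=\sqrt y$, for which $\mu=1$, gives~\eqref{eq:rhoc}. Since $\sinh x>x$, it follows that $0<\rho_c(-k)<\frac1{2\pi}$ for $k>0$. The other claims are read from the explicit formulae.
\end{proof}

The positivity of $\rho_c$ is the analogue of a lemma of Lieb and Wu~\cite{LW} for the Hubbard chain.

\begin{lemma}\label{lem:gamma}
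The functions $\gamma_s,\gamma_c$ of~\eqref{eq:gamma} have integrable derivatives, and
\[
\gamma_s(-\infty)=\frac{4\pi X_s}\Delta,\qquad\gamma_c(-\infty)=\frac{4\pi X_c}\Delta .
\]
As $y\to+\infty$, both $\gamma_s(y)$ and $\gamma_c(\sqrt y)$ equal $-4\pi\Delta/y+O(y^{-2})$.
\end{lemma}

\begin{proof}
The Fourier transform of $\ell_s(\cdot+\lambda_0)$ is $\pi(1-e^{-2c|t|})/|t|$. Multiplying by $1-\widehat R$ gives $\pi\tanh(ct)/t$, which is the transform of $\log|\coth(\pi\lambda/4c)|$. Hence
\[
f_s'(\lambda)=-\frac\pi{2c\sinh(\pi(\lambda-\lambda_0)/2c)}+\int_\R G(\lambda-k^2)\,\ell_c'(k)\,dk .
\]
As $\lambda\to+\infty$, $\gamma_s$ is therefore $2\pi$ times the average of $\ell_c'(k)$ with weight $G(\lambda-k^2)$, up to an exponentially small error. This gives the stated expansion, and $\gamma_s'=O(\lambda^{-2})$. As $\lambda\to-\infty$, expanding in powers of $e^{\pi\lambda/2c}$ shows that $\gamma_s$ converges exponentially fast, with its derivative, to
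\[
\frac{4\pi^2}{\sqrt{2c}}\,e^{-\pi\lambda_0/2c}+\frac{2\pi}{\sqrt{2c}}\int_\R e^{-\pi k^2/2c}\,\ell_c'(k)\,dk=\frac{4\pi X_s}\Delta .
\]

For $\gamma_c$, note that $\ell_s=-(\delta-a_2)*\log|\cdot-\lambda_0|$ and $G*(\delta-a_2)=a_1*(\delta-2R)$. Therefore $G*\ell_s=-(\delta-2R)*\log|\cdot-\alpha^2|$. On the whole real line,
\[
\tilde\ell(y)+\log|y-\alpha^2|=\re\Phi(y),\qquad\Phi(y):=\log(\sqrt y+\alpha)+\log(\sqrt y+\bar\alpha).
\]
It follows that $f_c(-\sqrt y)=-(\delta-2R)*\re\Phi(y)$ for $y>0$. This $\Phi$ has the form required in~\eqref{eq:stieltjes}, with
\[
\mu(x)=\frac\Delta{\Delta^2+(x-U/2)^2}+\frac\Delta{\Delta^2+(x+U/2)^2}.
\]
Comparing with~\eqref{eq:rhoc}, we see that for $k<0$, $\gamma_c(k)$ is $2\pi$ times the average of $\mu(x)$ with weight $1/\sinh(\pi(k^2+x^2)/2c)$. As $k\to-\infty$, it converges exponentially fast, with its derivative, to
\[
\frac{2\pi}{\sqrt{2c}}\int_\R e^{-\pi x^2/2c}\mu(x)\,dx=\frac{4\pi X_c}\Delta .
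\]
Finally, $f_c(k)=f_c(-k)+2\ell_c(k)$ and $\rho_c(k)=\frac1\pi-\rho_c(-k)$. So, as $k\to+\infty$, $\gamma_c(k)-2\pi\ell_c'(k)$ and its derivative are exponentially small.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} F.~C. Alcaraz and M.~J. Lazo, The Bethe ansatz as a matrix product ansatz, \emph{J. Phys. A} 37 (2004), L1.
\bibitem{And} P.~W. Anderson, Localized magnetic states in metals, \emph{Phys. Rev.} 124 (1961), 41.
\bibitem{Andrei} N. Andrei, Diagonalization of the Kondo Hamiltonian, \emph{Phys. Rev. Lett.} 45 (1980), 379.
\bibitem{BLZ} V.~V. Bazhanov, S.~L. Lukyanov and A.~B. Zamolodchikov, Integrable structure of conformal field theory, quantum KdV theory and thermodynamic Bethe ansatz, \emph{Comm. Math. Phys.} 177 (1996), 381.
\bibitem{BGJ} G. Benfatto, G. Gallavotti and I. Jauslin, Kondo effect in a fermionic hierarchical model, \emph{J. Stat. Phys.} 161 (2015), 1203.
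\bibitem{DdV} C. Destri and H.~J. de Vega, Unified approach to thermodynamic Bethe ansatz and finite size corrections for lattice models and field theories, \emph{Nucl. Phys. B} 438 (1995), 413.
\bibitem{dVW} H.~J. de Vega and F. Woynarovich, Method for calculating finite size corrections in Bethe ansatz systems: Heisenberg chain and six-vertex model, \emph{Nucl. Phys. B} 251 (1985), 439.
\bibitem{DKKMT} H. Duminil-Copin, K.~K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia, On the six-vertex model's free energy, \emph{Comm. Math. Phys.} 395 (2022), 1383; arXiv:2012.11675.
\bibitem{FLS} P. Fendley, F. Lesage and H. Saleur, A unified framework for the Kondo problem and for an impurity in a Luttinger liquid, \emph{J. Stat. Phys.} 85 (1996), 211.
\bibitem{GJ} G. Gallavotti and I. Jauslin, Kondo effect in the hierarchical $s$--$d$ model, \emph{J. Stat. Phys.} 161 (2015), 1231.
\bibitem{Gol} P.~S. Goldbaum, Existence of solutions to the Bethe Ansatz equations for the 1D Hubbard model: finite lattice and thermodynamic limit, \emph{Comm. Math. Phys.} 258 (2005), 317.
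\bibitem{Hew} A.~C. Hewson, \emph{The Kondo Problem to Heavy Fermions}, Cambridge University Press, 1993.
\bibitem{KO} N. Kawakami and A. Okiji, Exact expression of the ground-state energy for the symmetric Anderson model, \emph{Phys. Lett. A} 86 (1981), 483.
\bibitem{KBP} A. Kl\"umper, M.~T. Batchelor and P.~A. Pearce, Central charges of the 6- and 19-vertex models with twisted boundary conditions, \emph{J. Phys. A} 24 (1991), 3111.
\bibitem{Kon} J. Kondo, Resistance minimum in dilute magnetic alloys, \emph{Prog. Theor. Phys.} 32 (1964), 37.
\bibitem{Koz} K.~K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, \emph{Comm. Math. Phys.} 357 (2018), 1009.
\bibitem{KWW} H.~R. Krishna-murthy, J.~W. Wilkins and K.~G. Wilson, Renormalization-group approach to the Anderson model of dilute magnetic alloys. I, \emph{Phys. Rev. B} 21 (1980), 1003.
\bibitem{LW} E.~H. Lieb and F.~Y. Wu, The one-dimensional Hubbard model: a reminiscence, \emph{Physica A} 321 (2003), 1.
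\bibitem{MN} J.~M. Maillet and G. Niccoli, On quantum separation of variables, \emph{J. Math. Phys.} 59 (2018), 091417.
\bibitem{MR} M.~J. Martins and P.~B. Ramos, The quantum inverse scattering method for Hubbard-like models, \emph{Nucl. Phys. B} 522 (1998), 413.
\bibitem{Noz} P. Nozi\`eres, A ``Fermi-liquid'' description of the Kondo problem at low temperatures, \emph{J. Low Temp. Phys.} 17 (1974), 31.
\bibitem{OK} Y. \"Oz and A. Kl\"umper, A Hubbard model with integrable impurity, \emph{J. Phys. A} 52 (2019).
\bibitem{Sha} B.~S. Shastry, Decorated star-triangle relations and exact integrability of the one-dimensional Hubbard model, \emph{J. Stat. Phys.} 50 (1988), 57.
\bibitem{Skl} E.~K. Sklyanin, Quantum inverse scattering method. Selected topics, in \emph{Quantum Group and Quantum Integrable Systems}, World Scientific, 1992.
\bibitem{Sta} H.~R. Stahl, Proof of the BMV conjecture, \emph{Acta Math.} 211 (2013), 255.
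\bibitem{TW} A.~M. Tsvelick and P.~B. Wiegmann, Exact results in the theory of magnetic alloys, \emph{Adv. Phys.} 32 (1983), 453.
\bibitem{Wie} P.~B. Wiegmann, Towards an exact solution of the Anderson model, \emph{Phys. Lett. A} 80 (1980), 163.
\bibitem{Wil} K.~G. Wilson, The renormalization group: critical phenomena and the Kondo problem, \emph{Rev. Mod. Phys.} 47 (1975), 773.
\bibitem{Yam} K. Yamada, Perturbation expansion for the Anderson Hamiltonian. II, \emph{Prog. Theor. Phys.} 53 (1975), 970.
\bibitem{Yang} C.~N. Yang, Some exact results for the many-body problem in one dimension with repulsive delta-function interaction, \emph{Phys. Rev. Lett.} 19 (1967), 1312.
\bibitem{YY} C.~N. Yang and C.~P. Yang, One-dimensional chain of anisotropic spin-spin interactions. I, \emph{Phys. Rev.} 150 (1966), 321.
\bibitem{ZH} V. Zlati\'c and B. Horvati\'c, Series expansion for the symmetric Anderson Hamiltonian, \emph{Phys. Rev. B} 28 (1983), 6904.
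\end{thebibliography}

\end{document}
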